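\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algpseudocode}
\usepackage[hidelinks]{hyperref}
\usepackage{thmtools}
\usepackage{thm-restate}
\declaretheorem[numberwithin=section]{theorem}
\declaretheorem[numberlike=theorem]{definition}
\declaretheorem[numberlike=theorem]{lemma}
\usepackage[capitalize]{cleveref}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\eps}{\epsilon}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\Normal}{\mathcal{N}}

\title{The smoothed complexity of local search via signed sums of Gaussian vectors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Local search can take exponentially many steps, and smoothed analysis is the usual explanation of why it rarely does.
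For Max-Cut and other problems whose constraints have two Boolean variables, the smoothed complexity of the FLIP method is at most quasi-polynomial.
We determine it for constraints with three variables: it is $2^{\Theta(\sqrt n)}$.
The lower bound holds for every pivot rule, both for weighted Max-3SAT and for better-response dynamics in congestion games.
We also show that the Hartigan--Wong method for $k$-means does not have polynomial smoothed complexity, in contrast with Lloyd's method.
Already on $n$ independent Gaussian points in the plane it has improving sequences of length $2^{\Omega(k)}$, for $k$ up to order $\sqrt{n/\log n}$.

The lower bounds adapt an argument that Rademacher and Shu used to find an exponentially ill-conditioned submatrix in a Gaussian matrix.
We use it to find a starting solution at which the noise cancels to exponential accuracy and leaves a prescribed hard instance.
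\end{abstract}

\section{Introduction}\label{sec:intro}

Local search minimizes a cost over a finite set by making small changes that lower it.
The simplest example is the FLIP method for a function $F:\{0,1\}^n\to\RR$:

\medskip
\begin{algorithmic}
\State Start from some $x\in\{0,1\}^n$.
\While{flipping one coordinate of $x$ can strictly decrease $F$}
\State Choose such a coordinate and flip it.
\EndWhile
\end{algorithmic}
\medskip

\noindent
The choice in the loop is made by a \emph{pivot rule}.
We consider costs of the form
\begin{equation}\label{eq:F}
F(x)=\sum_{j=1}^m w_j\chi_j(x),\qquad \chi_j:\{0,1\}^n\to\{0,1\},
\end{equation}
and say that $F$ has \emph{arity} $q$ if each $\chi_j$ depends on at most $q$ variables.
Max-Cut has arity two.
Weighted Max-3SAT has arity three, with $\chi_j$ indicating that clause $j$ is violated.

Congestion games give another example.
Each player chooses a set of resources from a list of strategies, and pays $c_R(\ell)$ for each chosen resource $R$ that has $\ell$ users.
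A deviation helps a player exactly when it lowers the potential
$\sum_R\sum_{\ell\le \operatorname{load}(R)}c_R(\ell)$ \cite{Ros73}.
With two strategies per player this potential has the form \eqref{eq:F}, and the weights are the numbers $c_R(\ell)$.
In this case FLIP is better-response dynamics, and it stops at the pure Nash equilibria.

One of our results concerns a geometric problem.
The $k$-means cost of a partition of a finite set in $\RR^d$ into $k$ clusters is the sum of the squared distances from the points to the centroids of their clusters.
The Hartigan--Wong method \cite{HW79} moves one point at a time to another cluster, as long as this strictly lowers the cost.

\subsection{Our contributions and related work}

All of these methods take exponentially many steps in the worst case \cite{SY91,FPT04,MvR24}.
Smoothed analysis \cite{ST04} asks whether this survives a small random perturbation of the numerical input.
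As in the works on local search cited below, the quantity of interest is the length $T$ of the longest improving sequence of the perturbed instance, over all starting solutions and pivot rules.

\begin{definition}[following \cite{BV06}]\label{def:psc}
Add independent $\Normal(0,\sigma^2)$ noise to each number of an instance of size $n$ whose numbers lie in $[-1,1]$.
The method has \emph{polynomial smoothed complexity} if there is a polynomial $p$ such that $\prob\bigl(T\ge p(n,1/\sigma,1/\delta)\bigr)\le\delta$ for all instances, $\sigma$ and $\delta$.
\end{definition}

Much is known in arity two.
Etscheid and R\"oglin \cite{ER17} proved a quasi-polynomial bound for Max-Cut.
Angel, Bubeck, Peres and Wei \cite{ABPW17} proved a polynomial bound on complete graphs.
Chen, Guo, Vlatakis-Gkaragkounis, Yannakakis and Zhang \cite{CGVYZ20} obtained $n^{O(\sqrt{\log n})}/\sigma$ for all graphs and for all Boolean constraint problems of arity two.
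For congestion games, Giannakopoulos, Grosz and Melissourgos \cite{GGM24} proved polynomial bounds for restricted classes, for example when a deviation changes only a bounded number of resources.
Giannakopoulos \cite{Gia24} showed that approximate equilibria are reached in smoothed polynomial time in general.
These works leave open the case of FLIP in higher arity and the case of exact equilibria in general congestion games.
Our first result gives a negative answer in both cases.

\begin{restatable}{theorem}{thmlower}\label{thm:lower}
There is a constant $c>0$ such that for every large enough $n$ there exist
\begin{enumerate}
\item a weighted 3-SAT formula with at most $n$ variables and $O(n)$ clauses, and
\item a congestion game with at most $n$ players, two strategies per player, and $O(n)$ resources, each available to at most three players,
\end{enumerate}
whose weights and costs lie in $(0,1]$ and which have the following property.
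Let $0<\sigma\le c/\sqrt{\log n}$ and add independent $\Normal(0,\sigma^2)$ noise to every weight and cost.
With probability at least $1-1/n$, the weights are positive, the costs are positive and increasing in the load, and there is a starting point from which every pivot rule makes at least $2^{c\sqrt n}$ steps.
\end{restatable}

The exponent $\sqrt n$ cannot be improved, in any bounded arity.

\begin{restatable}{theorem}{thmupper}\label{thm:upper}
Let $F$ be as in \eqref{eq:F}, of arity $q$.
Let the weights be independent Gaussians with means in $[-1,1]$ and standard deviation $\sigma\le1$, and let $\delta\in(0,1)$.
With probability at least $1-\delta$, every improving sequence has length at most
\[
\frac{9m}{\sigma\delta^2}\;2^{(4q+1)\lceil\sqrt n\rceil}.
\]
\end{restatable}

Thus, for noise of inverse polynomial size, the smoothed complexity of FLIP jumps from at most quasi-polynomial in arity two to $2^{\Theta(\sqrt n)}$ in arity three.

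We turn to clustering.
Lloyd's method is exponential in the worst case \cite{Vat11}, but Arthur, Manthey and R\"oglin \cite{AMR11} showed that its smoothed complexity is polynomial.
For the Hartigan--Wong method, Manthey and van Rhijn \cite{MvR24} proved the smoothed bound $k^{12kd}\poly(n,k,d,1/\sigma)$ and left open whether a polynomial bound holds.
We show that it does not.

\begin{restatable}{theorem}{thmhw}\label{thm:hw}
For every $d\ge2$ there are constants $c,r_0>0$ with the following property.
Let $X$ consist of $n$ independent Gaussian points in $\RR^d$ with covariance $\sigma^2I_d$, and suppose that $m\ge2$ of their means lie in a ball of radius $\sigma$.
Let $k\le n/2$, and let $r$ be an integer with
\[
r_0\le r\le\min\bigl\{k/3,\ c\sqrt{m/\log m}\bigr\}.
\]
With probability at least $1-e^{-r}$, the Hartigan--Wong method on $X$ with $k$ clusters has an improving sequence of length at least $2^r$.
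\end{restatable}

When all means coincide we have $m=n$, so the method is superpolynomial even in the average case.
In fixed dimension, the exponent in the bound of \cite{MvR24} is therefore optimal up to a factor $O(\log k)$.
No special input is needed either: if $\sigma\le 1$, any $n$ means in $[0,1]^d$ satisfy the hypothesis with some $m\ge n(\sigma/(2\sqrt d))^d$.

The scope of the lower bounds is that of \cref{def:psc}.
The starting solution depends on the noise, and we claim nothing about random starting solutions or about other algorithms for finding a local optimum.
In \cref{thm:hw} we also choose the moves, so that theorem does not address a particular pivot rule.

Our proofs start from an idea of Rademacher and Shu \cite{RS20}.
They showed that some column of a wide Gaussian matrix is exponentially close to the span of $d-1$ other columns, where $d$ is the number of rows.
Each choice of columns succeeds with exponentially small probability, but there are exponentially many choices.
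They keep a Gilbert--Varshamov subfamily of choices with small overlaps, estimate the union from single and pairwise probabilities, and then use fresh randomness to raise the success probability.
In \cref{sec:sums} we apply these steps to signed sums of Gaussian vectors.
The conclusion is that $M$ binary choices can steer a noisy quantity to within $e^{-\Omega(M)}$ of a prescribed value.
Approximation results of this kind go back to Lueker \cite{Lue98}; see \cite{BCC22} for several dimensions.
We claim no novelty for them.

The binary choices are then stored in the starting solution.
A hard instance with $O(r)$ parameters needs $O(r)$ bits of accuracy in each, so it fits in a solution with $O(r^2)$ variables.
In arity three, a frozen third variable adjusts the interaction between the other two.
In $k$-means, the points that never move adjust the centroids.
The second case has an additional obstacle: the interaction between two moving points is determined by their individual costs (\cref{lem:add}), so it cannot be adjusted separately.
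The construction in \cref{sec:hw} is built around this identity.

The closest earlier result that we know is due to Michel and Scott \cite{MS23}.
They proved a smoothed lower bound of $2^{\Omega(\sqrt n)}$ for Max-Cut when a step may flip three vertices at once.
The plan of recovering a worst-case instance inside a perturbed one appears there, and we use their worst-case instance (\cref{lem:hard}).
Chains of gadgets in which each gadget triggers the next one twice are familiar from \cite{Vat11,MvR24}.
The proof of \cref{thm:upper} is a rank argument in the tradition of \cite{ER17}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

Norms are Euclidean.
A \emph{signed sum} of $g_1,\dotsc,g_N$ is a sum $\sum_i\xi_ig_i$ with $\xi\in\{\pm1\}^N$.
The letters $c$ and $C$, without subscripts, denote positive constants that may change between occurrences and depend at most on the ambient dimension.

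\subsection{Separated families of sign vectors}

We need a version of the Gilbert--Varshamov bound that also controls the average overlap.

\begin{lemma}\label{lem:gv}
Let $N$ be large enough and $L=\lceil e^{N/20}\rceil$.
There are $\xi^1,\dotsc,\xi^L\in\{\pm1\}^N$ whose overlaps $\rho_{ab}=\xi^a\cdot\xi^b/N$ satisfy
\[
\max_{a\ne b}\abs{\rho_{ab}}\le\frac12,\qquad\sum_{a\ne b}\abs{\rho_{ab}}\le\frac{2L^2}{\sqrt N}.
\]
\end{lemma}
\begin{proof}
Choose the vectors independently and uniformly.
By Hoeffding's inequality the first condition fails with probability at most $L^2e^{-N/8}<1/2$.
Since $\E\abs{\rho_{ab}}\le N^{-1/2}$, the second fails with probability at most $1/2$.
\end{proof}

\subsection{Changing the mean by rejection}

\begin{lemma}\label{lem:thin}
Let $\mu,\nu\in\RR^d$ with $\norm{\mu-\nu}\le5$, and let $p=2^{-d/2}e^{-25}$.
There is a randomized test that accepts a sample of $\Normal(\mu,I_d)$ with probability $p$, such that an accepted sample has law $\Normal(\nu,I_d/2)$.
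\end{lemma}
\begin{proof}
The ratio of the first density to the second is $2^{-d/2}\exp(\norm{x-\nu}^2-\norm{x-\mu}^2/2)$.
It is at least $p$ because $\norm{x-\mu}^2\le2\norm{x-\nu}^2+2\norm{\mu-\nu}^2$.
Accept $x$ with probability $p$ divided by this ratio.
\end{proof}

\subsection{The cost of adding points to a cluster}

For a set $K$ of $N$ points with centroid $z$, write $u(y,K)=\frac N{N+1}\norm{y-z}^2$.

\begin{lemma}\label{lem:add}
Adding a point $y$ to $K$ increases its $k$-means cost by $u(y,K)$.
Adding two points $y,y'$ increases it by $u(y,K)+u(y',K)+J$, where
\[
J=\frac{\norm{y-y'}^2-u(y,K)-u(y',K)}{N+2}.
\]
\end{lemma}
\begin{proof}
Adding a set $Y$ increases the cost by
$\sum_{y\in Y}\norm{y-z}^2-\norm{\sum_{y\in Y}(y-z)}^2/(N+\abs Y)$.
This gives the first claim.
For the second, let $\alpha=\norm{y-z}^2$ and $\beta=\norm{y'-z}^2$.
Then $\norm{y+y'-2z}^2=2\alpha+2\beta-\norm{y-y'}^2$, so the increase is $(N\alpha+N\beta+\norm{y-y'}^2)/(N+2)$.
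Now substitute $N\alpha=(N+1)u(y,K)$ and $N\beta=(N+1)u(y',K)$.
\end{proof}

\subsection{A quadratic polynomial with one long descent}

The next lemma is a signed form of the construction in \cite{MS23}.
We include the verification because we need the absence of ties.

\begin{lemma}\label{lem:hard}
For every $r\ge1$ there is a multilinear quadratic polynomial $f$ in $8r+1$ Boolean variables such that:
\begin{enumerate}
\item Its coefficients are at most $8^{r+2}$ in absolute value. It has $13r$ quadratic monomials, and each variable is in at most six of them.
\item Every flip, at every point, changes $f$ by a nonzero integer.
\item From the all-ones point there is exactly one maximal improving sequence, and its length is at least $3^r$.
\end{enumerate}
\end{lemma}
\begin{proof}
We describe a function $h$ of $\pm1$ spins that is to be maximized.
Then $f$ is $-h$, written in $0/1$ variables, without its constant term.

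Level $0$ has one spin, denoted both $a_0$ and $b_0$.
For $1\le i\le r$, level $i$ has spins $v_1,\dotsc,v_8$, and we write $a_i=v_1$ and $b_i=v_8$.
This level contributes
\begin{multline*}
8^i\,(7v_1v_2+5v_2v_3+5v_3v_4+3v_4v_5+3v_5v_6+v_6v_7+v_7v_8)\\
+8^i\,a_{i-1}(v_2-v_4+v_6)+b_{i-1}(v_3-v_5+v_7)
\end{multline*}
to $h$.
Finally, add the term $-8^{r+1}a_r$.
Part 1 is immediate.

Say that a spin \emph{prefers} the sign of its coefficient in $h$ given the other spins, and is \emph{unstable} if it has the opposite value.
Comparing weights shows that this coefficient is always a nonzero integer, which is part 2.
It also gives the following rules at level $i$.
\begin{itemize}
\item The spins $v_2,v_4,v_6,v_8$ prefer $v_1,v_3,v_5,v_7$, respectively.
\item Each of $v_3,v_5,v_7$ prefers the common value of its two neighbors in the level, if they agree. Otherwise they prefer $b_{i-1},-b_{i-1},b_{i-1}$, respectively.
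\item The spin $a_{i-1}$ prefers the sign of $v_2-v_4+v_6$. The spin $a_r$ prefers $-1$.
\end{itemize}

Suppose that all spins of levels $0,\dotsc,i$ have the same value and that $a_i$ is the only unstable spin.
We claim that the next $L_i$ flips are forced, where $L_0=1$ and $L_i=3L_{i-1}+8$.
Moreover, they reverse all of these levels and leave them stable, and $b_i$ flips only in the last step.
Call this a run of level $i$.
By the rules, no higher spin changes its preference before $b_i$ flips.

The claim is clear for $i=0$.
For $i\ge1$, suppose by symmetry that the common value is $+1$.
First $v_1$ and $v_2$ flip.
Now $v_3$ is held by $b_{i-1}=1$, and only $a_{i-1}$ is unstable, so a run of level $i-1$ follows.
It ends with $b_{i-1}=-1$, which makes $v_3$ and then $v_4$ flip.
Now $v_5$ is held by $b_{i-1}=-1$ and $a_{i-1}$ prefers $+1$, so a second run follows.
It makes $v_5$ and $v_6$ flip.
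Now $v_7$ is held by $b_{i-1}=1$ and $a_{i-1}$ prefers $-1$.
After a third run, $v_7$ and $v_8$ flip.
This proves the claim, and the case $i=r$ is part 3.
\end{proof}

\section{Signed sums of Gaussian vectors}\label{sec:sums}

This section shows that some signed sum of independent Gaussians is exponentially close to a given target.
The first lemma follows the scheme of \cite{RS20}.
We combine the single and pairwise probabilities through Chebyshev's inequality, in place of Bonferroni's, so that the failure probability tends to zero.

\begin{lemma}\label{lem:hit}
Fix $d\ge1$.
Let $N$ be large enough, let $g_1,\dotsc,g_N$ be independent standard Gaussian vectors in $\RR^d$, and let $\norm t\le\sqrt N$.
With probability at least $1-C/\sqrt N$, some signed sum of the $g_i$ is within $e^{-N/(50d)}$ of $t$.
\end{lemma}
\begin{proof}
Take the family of \cref{lem:gv} and set $Y_a=N^{-1/2}\sum_i\xi^a_ig_i$.
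Each $Y_a$ is standard Gaussian, and $Y_a,Y_b$ have cross-covariance $\rho_{ab}I_d$.
Let $Q$ be the ball with center $t/\sqrt N$ and radius $e^{-N/(40d)}$.
It lies in the ball of radius $2$ about the origin, so $\pi:=\prob(Y_a\in Q)\ge ce^{-N/40}$.

Consider the joint density of such a pair with correlation $\rho$, divided by the joint density for $\rho=0$.
This ratio is smooth on the compact set where $\abs\rho\le1/2$ and both arguments have norm at most $2$.
It equals $1$ at $\rho=0$, so it is at most $1+C\abs\rho$ on that set.
Hence
\[
\prob(Y_a\in Q,\ Y_b\in Q)\le(1+C\abs{\rho_{ab}})\,\pi^2\qquad(a\ne b).
\]
Let $Z$ be the number of indices $a$ with $Y_a\in Q$.
Then
\[
\prob(Z=0)\le\frac{\operatorname{Var}Z}{(\E Z)^2}
\le\frac1{L\pi}+\frac C{L^2}\sum_{a\ne b}\abs{\rho_{ab}}\le\frac C{\sqrt N}.
\]
If $Z>0$, some signed sum is within $\sqrt Ne^{-N/(40d)}\le e^{-N/(50d)}$ of $t$.
\end{proof}

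In dimension one we will need more distant targets and a smaller failure probability.
We first cover a constant fraction of an interval and then hit the covered set with fresh variables.

\begin{lemma}\label{lem:boost}
Let $M$ be large enough, let $g_1,\dotsc,g_M$ be independent standard Gaussians, and let $\abs t\le M/10$.
With probability at least $1-M^{-5}$, some signed sum of the $g_i$ is within $e^{-cM}$ of $t$.
\end{lemma}
\begin{proof}
Let $N=\lfloor M/48\rfloor$, and let $H$ be the largest power of two not exceeding $M/4$.
Split the variables into twelve blocks of size $N$, a set $I$ of size $H$, and a remainder $I'$ of size at least $M/2$.

For a block, let $V$ be the set of points of $[-\sqrt N,\sqrt N]$ that are within $e^{-N/50}$ of one of its signed sums.
By \cref{lem:hit}, Fubini's theorem and Markov's inequality, $V$ has length at least $\sqrt N$ except with probability $O(N^{-1/2})$.
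So, except with probability $O(M^{-6})$, some block has this property.
Fix such a block and its set $V$, and give the sign $+1$ to the other eleven blocks.
Except with probability $e^{-\Omega(M)}$, the plain sum of every block is at most $M/200$ in absolute value.
The remaining target $t_1$ then satisfies $\abs{t_1}\le M/5$.

Except with probability $e^{-\Omega(M)}$, we have $\sum_{i\in I'}\abs{g_i}\ge M/4$ and $\max_{i\in I'}\abs{g_i}\le\sqrt M$.
Changing signs one at a time takes the signed sum over $I'$ from $-\sum_{I'}\abs{g_i}$ to $\sum_{I'}\abs{g_i}$ in steps of size at most $2\sqrt M$.
We can therefore choose these signs so that the remaining target $t_2$ satisfies $\abs{t_2}\le\sqrt M$.

The rows of a Hadamard matrix give $H$ signed sums over $I$.
They have law $\Normal(0,H)$ and are independent of each other and of $(t_2,V)$.
The set $t_2-V$ lies in $[-2\sqrt M,2\sqrt M]$ and has length at least $\sqrt N$.
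Since $H>M/8$, each of these sums falls in it with probability at least a constant.
One of them does so except with probability $e^{-\Omega(M)}$.
By the definition of $V$, the signs of the fixed block then bring the total within $e^{-N/50}$ of $t$.
\end{proof}

\section{On the smoothed complexity of Max-3SAT and congestion games}\label{sec:arity}

Here we prove the two bounds for costs of the form \eqref{eq:F}.
For the lower bound, we attach many switches to each monomial of the polynomial $f$ of \cref{lem:hard}.
A switch is stable in both of its positions, and its position changes the coefficient of its monomial by a Gaussian amount.
The unperturbed instance contains only the list of monomials of $f$.
The coefficients of $f$ are produced from the noise by setting the switches.

\subsection{Switches}

Let $e$ be a set of one or two variables of $f$.
A \emph{switch} for $e$ has two new variables $y,y'$, and consists of a \emph{table} and a \emph{lock}.

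\paragraph{Max-3SAT.}
The table consists of all $2^{\abs e+1}$ clauses that contain exactly the variables $e\cup\{y\}$, each with weight $1/4$.
The lock consists of the clauses $y\vee\neg y'$ and $\neg y\vee y'$, each with weight $1$.

\paragraph{Congestion games.}
Each variable is a player with strategies $0$ and $1$.
The table has one resource for each assignment $\alpha$ to $e\cup\{y\}$.
Each of these players uses that resource exactly when its strategy agrees with $\alpha$, and the cost at load $\ell$ is $\ell/100$.
The lock has two resources, each with cost $1/10$ at load one and cost $1$ at load two.
For $s\in\{0,1\}$, resource $s$ is used by $y$ when $y=s$, and by $y'$ when $y'\ne s$.

\medskip
In both cases let $\tau(x_e,y)$ be the contribution of the perturbed table to $F$.
Let $G_y$ be the coefficient of $\prod_{v\in e}x_v$ in the multilinear expansion of $\tau(\cdot,y)$.

\begin{lemma}\label{lem:switch}
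Both kinds of switch have the following properties.
\begin{enumerate}
\item The values of $\tau$ are jointly Gaussian, with a common mean and with standard deviations at most $4\sigma$.
\item The variables $(G_0+G_1)/2$ and $(G_0-G_1)/2$ are independent centered Gaussians. Their standard deviations are at most $16\sigma$, and that of the second is at least $\sigma/2$.
\item Suppose that all noise terms are at most $1/300$ in absolute value. At any point with $y=y'$, flipping $y$ or $y'$ increases $F$.
\end{enumerate}
\end{lemma}
\begin{proof}
In the formula, exactly one clause of the table is violated at any point.
In the game, the multiset of loads of the table is the same at every point, and the loads add up to at most $12$.
This gives part 1.

Each $G_y$ is an alternating sum of at most four values of $\tau$.
So it is centered and has standard deviation at most $16\sigma$.
The law of $\tau$ is invariant under $y\mapsto1-y$, so $G_0$ and $G_1$ have equal variances.
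Their sum and difference are therefore independent.
One noise term occurs only in the value $\tau(1,\dotsc,1,0)$.
It is the noise on the clause violated by that assignment, or on the cost at full load of the resource of that assignment.
It has coefficient $1$ in $G_0-G_1$, which gives the lower bound in part 2.

For part 3, the flip increases the contribution of the lock by at least $9/10-2/300$.
It changes $\tau$ by at most $8/300$, and nothing else depends on $y$ or $y'$.
\end{proof}

\subsection{The lower bound}

With the switches in hand, we return to the first theorem of the introduction.

\thmlower*
\begin{proof}
Take $f$ from \cref{lem:hard}.
Let $\mathcal E$ consist of its $8r+1$ single variables and its $13r$ interacting pairs, and let $f_e$ be the coefficient of $e\in\mathcal E$.
Put
\[
\lambda=\sigma\,8^{-r-2},\qquad M=\lceil C_1r\rceil,
\]
where $C_1$ is a large absolute constant.
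The instance consists of $M_e$ switches for each $e\in\mathcal E$, where $M_e=M$ for a pair and $M_e=2\cdot10^4M$ for a single variable.
It has $O(r^2)$ variables and noise terms, so we may take $r$ to be a small constant times $\sqrt n$.
If the constant $c$ in the bound on $\sigma$ is small enough, then all noise terms are at most $1/300$ in absolute value, except with probability $n^{-2}$.
On this event the weights and costs are positive and the costs are increasing.

Fix values with $y=y'$ in every switch.
Then $F$ becomes a quadratic polynomial in the variables of $f$, and its nonconstant monomials belong to $\mathcal E$.
For switch $j$ of $e$, put $\xi_j=(-1)^{y}$.
By \cref{lem:switch}, the coefficient of $e$ is
\[
F_e=A_e+B_e+s_e\sum_{j=1}^{M_e}\xi_jg_j,\qquad \sigma/2\le s_e\le16\sigma.
\]
Here $s_eg_j$ is the variable $(G_0-G_1)/2$ of switch $j$, so the $g_j$ are independent standard Gaussians.
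The term $A_e$ is the sum of the variables $(G_0+G_1)/2$, and it is independent of the $g_j$.
If $e$ is a pair, then $B_e=0$.
If $e=\{v\}$, then $B_e$ collects the terms linear in $x_v$ from the switches of the pairs that contain $v$.

Except with probability $e^{-\Omega(M)}$, we have $\abs{A_e}\le\sigma M_e/100$.
To bound $B_e$, note that it receives contributions from at most $6M$ independent switches.
Whatever its position, such a switch contributes at most
$\sum_{y\in\{0,1\}}\abs{\tau(1,0,y)-\tau(0,0,y)}$ in absolute value, where the first argument is $x_v$.
This variable has mean at most $16\sigma$ and is subgaussian at scale $\sigma$.
Thus, except with probability $e^{-\Omega(M)}$,
\[
\abs{B_e}\le200\,\sigma M=\sigma M_e/100
\]
for all positions of these switches.

We set the switches of the pairs first, and then those of the single variables.
When we reach $e$, the number
\[
t_e=\frac{\lambda f_e-A_e-B_e}{s_e}
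\]
is independent of the variables $g_j$ that belong to $e$.
Since $\abs{\lambda f_e}\le\sigma$, the bounds above give $\abs{t_e}\le2+M_e/25\le M_e/10$.
By \cref{lem:boost}, except with probability $M^{-5}$ we can choose the signs so that
\begin{equation}\label{eq:tuned}
\abs{F_e-\lambda f_e}\le16\sigma e^{-cM}\le\lambda/10.
\end{equation}
The last inequality holds when $C_1$ is large enough.
The total failure probability is $O(rM^{-5})+n^{-2}\le1/n$.

Start with the switches in these positions and with all variables of $f$ equal to one.
By part 3 of \cref{lem:switch}, no switch variable ever flips.
Each variable of $f$ occurs in at most seven members of $\mathcal E$.
By \eqref{eq:tuned}, flipping it changes $F$ by $\lambda$ times the change in $f$, up to an error of $7\lambda/10$.
The change in $f$ is a nonzero integer, so the two changes have the same sign.
Every pivot rule therefore follows the sequence of \cref{lem:hard}, which has at least $3^r$ steps.
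\end{proof}

\subsection{The upper bound}

The matching bound comes from a union bound.
The point is that the first few flips of distinct variables in any stretch of an improving sequence have a short description.

\thmupper*
\begin{proof}
Let $\rho=\lceil\sqrt n\rceil$ and $\eps=(\sigma\delta/2)\,2^{-4q\rho}$.
A flip from $x$ to $x'$ lowers $F$ by $w\cdot\Delta$, where $\Delta=(\chi_j(x)-\chi_j(x'))_j\in\{0,\pm1\}^m$.
For an improving flip, $\Delta\ne0$.

Fix $\rho$ flips of distinct variables, all with $\Delta\neq0$.
Repeat the following while any of them remain.
Select a remaining flip and an index $j$ in the support of its vector.
Then delete all flips of variables on which $\chi_j$ depends, including the selected one.
This produces vectors $\Delta_1,\dotsc,\Delta_s$ and indices $j_1,\dotsc,j_s$, with $s\ge\rho/q$, such that
\[
\Delta_a(j_a)=\pm1,\qquad \Delta_b(j_a)=0\quad\text{for } b>a.
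\]
Integrate over $w_{j_1},w_{j_2},\dotsc$ in this order.
Each density is at most $1/\sigma$, so the probability that all $\rho$ flips have gains in $(0,\eps]$ is at most $(\eps/\sigma)^s\le(\delta/2)\,2^{-4\rho^2}$.

Now consider $2^\rho$ consecutive flips of an improving sequence.
They visit $2^\rho+1$ distinct points, so they involve at least $\rho$ distinct variables.
Take the first $\rho$ such variables and the first flip of each.
These flips occur at points that agree with the first point of the stretch outside those $\rho$ variables.
The number of possible lists of flips is therefore at most
$2^n\,n^\rho\,2^{\rho^2}\le2^{4\rho^2}$.
By a union bound, with probability at least $1-\delta/2$, every stretch of $2^\rho$ improving flips gains more than $\eps$.

The range of $F$ is at most $\sum_j\abs{w_j}$.
By Markov's inequality this is at most $4m/\delta$ with probability at least $1-\delta/2$.
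Every improving sequence then has length at most $2^\rho\bigl(4m/(\delta\eps)+1\bigr)$, which implies the stated bound.
\end{proof}

\section{On the smoothed analysis of the Hartigan--Wong method}\label{sec:hw}

In the last section we prove \cref{thm:hw}.
Only $r$ points will move.
The other points form fixed cores whose centroids are placed by \cref{lem:hit}.
Each moving point has almost the same cost in all the clusters that it visits.
We choose these costs so that the interaction $J$ of \cref{lem:add} almost vanishes for consecutive moving points.
The small part that remains lets each moving point send the next one through its clusters twice.

\begin{definition}\label{def:ladder}
Let $r\ge2$, $N\ge6$ and $\delta_i=(4N+8)^{-i}$.
A \emph{ladder} in $X$ consists of distinct points $y_1,\dotsc,y_r\in X$, numbers $\rho_1,\dotsc,\rho_r$, and $3r-1$ disjoint $N$-point subsets of $X\setminus\{y_1,\dotsc,y_r\}$, called \emph{cores}:
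\[
C_{0,1},\qquad C_{i,1},\ C_{i,2}\quad(1\le i<r),\qquad D_i\quad(1\le i\le r).
\]
We require that $\norm{y_i-y_{i+1}}^2=\rho_i+\rho_{i+1}$ for $i<r$, and that
\begin{equation}\label{eq:levels}
\bigl|u(y_i,K)-\rho_i-h\delta_i\bigr|\le\delta_i/10,\qquad
h=\begin{cases}
4&\text{if }K=C_{i-1,1}\text{ or }K=C_{i-1,2},\\
3&\text{if }K=C_{i,1},\\
2&\text{if }K=C_{i,2},\\
1&\text{if }K=D_i,
\end{cases}
\end{equation}
whenever the indicated core is defined.
\end{definition}

\begin{lemma}\label{lem:run}
Let $k\ge3r$.
Suppose that $X$ contains a ladder and at least $k$ further points.
Then the Hartigan--Wong method with $k$ clusters has an improving sequence of length at least $2^r$.
\end{lemma}
\begin{proof}
Each core lies in its own cluster, which we denote by the same symbol.
The points outside the ladder are divided arbitrarily among the other $k-3r+1$ clusters.
Only the points $y_i$ move, and $y_i$ visits only the clusters listed for it in \eqref{eq:levels}.

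Call $u(y_i,K)-\rho_i$ the \emph{offset} of $y_i$ in $K$.
By \cref{lem:add}, the $k$-means cost equals a constant, plus the current offsets, plus a term $J$ for each cluster that contains two moving points.
Such a cluster is some $C_{i,a}$, and it contains $y_i$ and $y_{i+1}$.
Since $\norm{y_i-y_{i+1}}^2=\rho_i+\rho_{i+1}$, the term $-J$ is the sum of their offsets divided by $N+2$.
The first offset lies in $[1.9\,\delta_i,\,3.1\,\delta_i]$ and the second in $[0,\,4.1\,\delta_{i+1}]$.
Using $\delta_i=4(N+2)\delta_{i+1}$ and $N\ge6$, we get
\begin{equation}\label{eq:J}
7.6\,\delta_{i+1}\le-J\le\delta_i/2.
\end{equation}

We define a procedure $\mathrm{Run}(i)$.
It starts when $y_i$ is the only moving point in some $C_{i-1,a}$, and $y_j\in D_j$ for all $j>i$.
It moves only $y_i,\dotsc,y_r$, and it ends with $y_j\in D_j$ for all $j\ge i$.
The procedure $\mathrm{Run}(r)$ moves $y_r$ to $D_r$, which lowers the cost by at least $2.8\,\delta_r$.
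For $i<r$, $\mathrm{Run}(i)$ consists of the following steps.
\begin{enumerate}
\item Move $y_i$ to $C_{i,1}$.
\item Move $y_{i+1}$ from $D_{i+1}$ to $C_{i,1}$.
\item Move $y_i$ to $C_{i,2}$.
\item Execute $\mathrm{Run}(i+1)$.
\item Move $y_{i+1}$ from $D_{i+1}$ to $C_{i,2}$.
\item Move $y_i$ to $D_i$.
\item Execute $\mathrm{Run}(i+1)$.
\end{enumerate}
Steps 3 and 6 leave $y_{i+1}$ as the only moving point in its cluster, so both recursive calls are valid.

Steps 1, 3 and 6 lower the offset of $y_i$ by at least $0.8\,\delta_i$.
Steps 3 and 6 also remove one term $J$, which by \eqref{eq:J} raises the cost by at most $0.5\,\delta_i$.
Steps 2 and 5 raise the offset of $y_{i+1}$ by at most $3.2\,\delta_{i+1}$, and create a term $J\le-7.6\,\delta_{i+1}$.
Thus every move is improving.

The number of moves in $\mathrm{Run}(i)$ satisfies $T_r=1$ and $T_i=2T_{i+1}+5$.
Hence $T_1=3\cdot2^r-5\ge2^r$.
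Start with $y_1\in C_{0,1}$ and $y_j\in D_j$ for $j>1$, and execute $\mathrm{Run}(1)$.
\end{proof}

It remains to find a ladder among Gaussian points.

\begin{lemma}\label{lem:ladder}
Fix $d\ge2$.
There is a constant $C_2$ such that the following holds for all large enough $r$.
Any set of at least $C_2r^2\log r$ independent points with laws $\Normal(\mu_j,I_d)$, where $\norm{\mu_j}\le1$, contains a ladder with $r$ moving points with probability at least $1-e^{-r}$.
\end{lemma}
\begin{proof}
Let $N=\lceil Cr\log r\rceil$, with $C$ so large that $e^{-N/(50d)}\le\delta_r/50$ for large $r$.
We reveal the points in a sequence of trials.
Each trial uses $O(N)$ fresh points and attempts to produce the next part of the ladder.
We will show that, given the past, it succeeds with probability at least a constant $c_1>0$.

\emph{The moving points.}
We maintain $\norm{y_i}\le2$ and $\rho_i\in[1,2]$.
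Any fresh point of norm at most $2$ can serve as $y_1$, with $\rho_1=1$.
Given $y_i$ and $\rho_i$, let $y^*$ be the point at distance $\sqrt{\rho_i+3/2}\in[1.58,1.88]$ from $y_i$, on a ray from $y_i$ through the origin.
Then $\norm{y^*}\le1.88$.
A fresh point is within $1/10$ of $y^*$ with at least constant probability.
In that case we take it as $y_{i+1}$ and set $\rho_{i+1}=\norm{y_i-y_{i+1}}^2-\rho_i$.
We have $\norm{y_{i+1}}\le2$ and $\abs{\rho_{i+1}-3/2}\le0.39$, as required.

\emph{The targets.}
For each core we choose a point $\nu$ such that a centroid at $\nu$ would make the left side of \eqref{eq:levels} zero.
For $C_{0,1}$ and the $D_i$, this prescribes the squared distance from $\nu$ to one moving point, and the prescribed value lies in $[1,3]$.
For $C_{i,a}$ with $i\ge1$, it prescribes the squared distances to $y_i$ and $y_{i+1}$:
\[
\alpha=(1+1/N)(\rho_i+h\delta_i),\qquad
\beta=(1+1/N)(\rho_{i+1}+4\delta_{i+1}),\qquad h\in\{2,3\}.
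\]
Here $\alpha,\beta\in[1,3]$ and
\[
0\le\alpha+\beta-\norm{y_i-y_{i+1}}^2\le2\le2\sqrt{\alpha\beta}.
\]
So the three distances are the sides of a triangle, and $\nu$ exists because $d\ge2$.
In all cases $\norm\nu\le4$.
If the centroid of the core is within $\delta_r/50$ of $\nu$, then the relevant squared distances are off by at most $\delta_r/10$, and \eqref{eq:levels} holds.

\emph{The cores.}
A trial for the target $\nu$ applies the test of \cref{lem:thin} to $\lceil4N/p\rceil$ fresh points.
With probability at least $1/2$, at least $2N$ of them are accepted.
Conditionally on this, the first $2N$ accepted points $a_1,b_1,\dotsc,a_N,b_N$ are independent with law $\Normal(\nu,I_d/2)$.
The differences $g_j=a_j-b_j$ are standard Gaussian, and they are independent of
\[
A=\sum_{j=1}^N(a_j+b_j-2\nu)\sim\Normal(0,NI_d).
\]
Given signs $\xi$, form a core by taking $a_j$ if $\xi_j=1$ and $b_j$ otherwise.
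Its centroid is
\[
\nu+\frac1{2N}\Bigl(A+\sum_{j=1}^N\xi_jg_j\Bigr).
\]
With at least constant probability $\norm A\le\sqrt N$.
Then \cref{lem:hit}, with $t=-A$, shows that with probability at least $1/2$ some choice of signs puts the centroid within $e^{-N/(50d)}\le\delta_r/50$ of $\nu$.

We need $4r-1$ successful trials.
By a Chernoff bound, $\lceil8r/c_1\rceil$ trials suffice except with probability $e^{-r}$.
Together they use $O(rN)=O(r^2\log r)$ points.
\end{proof}

The two lemmas combine to give our last theorem.

\thmhw*
\begin{proof}
Translating and scaling $X$ does not change the improving sequences.
We may thus assume that $\sigma=1$ and that $m$ of the means have norm at most $1$.
If $c$ is small enough, then $\lceil C_2r^2\log r\rceil\le m/2$.
Apply \cref{lem:ladder} to that many of these $m$ points.
With probability at least $1-e^{-r}$ they contain a ladder.
At least $n/2\ge k$ points lie outside it, so \cref{lem:run} gives an improving sequence of length at least $2^r$.
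\end{proof}

\end{document}
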